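\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\eps{\varepsilon}
\newcommand\Cor{\mathcal{C}}
\newcommand\W{\mathsf{B}}
\newcommand\covol{\operatorname{covol}}

\begin{document}
\title{An almost polynomial inverse theorem for the Gowers $U^4$-norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be prime, let $f:\Z/N\Z\to\C$ be $1$-bounded with $\|f\|_{U^4}\geq\delta$, and put $M=C_\eps\log^{1+\eps}(1/\delta)$. We show that $f$ has average correlation at least $e^{-M}$ with cubic phases on the translates of a Bohr set of rank at most $M$ and radius at least $e^{-M}$. We also show that a $1$-bounded function on $[N]$ with $U^4$-norm at least $\delta$ has correlation $\exp(-O_\eps(\log^{2+\eps}(1/\delta)))$ with a single nilsequence of dimension $O_\eps(\log^{2+\eps}(1/\delta))$. The exponent $2$ in the dimension is best possible. Earlier bounds had an unspecified constant in place of each of these exponents. The only deep input is Raghavan's form of the Freiman--Ruzsa theorem.
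\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\noindent\textsc{notation}. We write $[N]=\{1,\dots,N\}$ and $e(t)=e^{2\pi it}$, and $\|t\|_{\R/\Z}$ is the distance from $t$ to $\Z$. Averages over finite sets are denoted by $\E$. A function is $1$-bounded if its modulus never exceeds $1$. On $\Z/N\Z$ we put $\widehat g(\xi)=\E_n g(n)e(-\xi n/N)$. A map $\phi$ \emph{respects} an additive quadruple $x_1+x_2=x_3+x_4$ in its domain if $\phi(x_1)+\phi(x_2)=\phi(x_3)+\phi(x_4)$. The letter $C_\eps$ denotes a constant that depends only on $\eps$ and may change between occurrences.

\section{Introduction}

This paper is about the bounds in the inverse theorem for the Gowers $U^4$-norm. For a function $f$ on a finite abelian group write $\Delta_hf(x)=f(x+h)\overline{f(x)}$ and
\[ \|f\|_{U^k}=\big(\E_{x,h_1,\dots,h_k}\Delta_{h_1}\cdots\Delta_{h_k}f(x)\big)^{1/2^k}. \]
For $f:[N]\to\C$ one extends $f$ by zero to a cyclic group of order at least $2^kN$ and divides its norm by that of $1_{[N]}$.

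Green, Tao and Ziegler \cite{gtz4} proved that a $1$-bounded $f:[N]\to\C$ with $\|f\|_{U^4}\geq\delta$ has correlation $\gg_\delta1$ with a degree $3$ nilsequence $F(g(n)\Gamma)$ of complexity $O_\delta(1)$. They treated the higher norms in \cite{gtz}. Manners \cite{manners} obtained dimension $\delta^{-O(1)}$ and doubly exponential bounds for the other parameters. Leng \cite{leng} reduced the dimension for $U^4$ to $\log^C(1/\delta)$ and raised the correlation to $\exp(-\log^C(1/\delta))$, where $C$ is an unspecified absolute constant. Leng, Sah and Sawhney extended this to all the Gowers norms \cite{lss}, and they showed in \cite{lss5} that for $U^4$ the nilsequence may be replaced by a locally cubic phase on a shifted Bohr set. For $U^4$ in other groups see Mili\'cevi\'c \cite{milicevic}.

In $\mathbb{F}_p^n$, Green and Peluse \cite{gp} have recently proved a polynomial $U^4$ inverse theorem. In cyclic groups even the bounds for $U^3$ are tied to those in Freiman's theorem \cite{gt-equiv}, for which the polynomial conjecture is open. Raghavan \cite{raghavan} has, however, proved the Freiman--Ruzsa theorem with $\log^{1+\eps}K$ in place of the conjectured $\log K$. Our main result is a $U^4$ inverse theorem of that quality. It has the shape of the local $U^3$ inverse theorem of Green and Tao \cite{gt-u3}.

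The \emph{Bohr set} with frequencies $\gamma_1,\dots,\gamma_D\in\Z/N\Z$ and radius $\rho$ is $\{n:\|\gamma_in/N\|_{\R/\Z}\leq\rho\text{ for all }i\}$, and $D$ is its \emph{rank}. A map from this set to $\R/\Z$ is \emph{locally cubic} if its alternating sum vanishes on every $4$-dimensional parallelepiped contained in the set.

\begin{theorem}[Local inverse theorem]\label{local}
Let $0<\eps<1$ and $0<\delta\leq1/3$, and put $M=C_\eps\log^{1+\eps}(1/\delta)$. Let $N$ be prime, and let $f:\Z/N\Z\to\C$ be $1$-bounded with $\|f\|_{U^4}\geq\delta$. Then there is a Bohr set $B$, of rank at most $M$ and radius at least $e^{-M}$, and there are locally cubic maps $\phi_y:B\to\R/\Z$, such that
\[ \E_{y\in\Z/N\Z}\big|\E_{x\in B}f(y+x)e(-\phi_y(x))\big|\geq e^{-M}. \]
\end{theorem}

The constant function $f=\delta$ shows that the correlation is optimal apart from the $\eps$. For a single nilsequence we obtain the following. Our conventions on Mal'cev bases and Lipschitz norms are those of \cite[\S2]{gt-nil}.

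\begin{theorem}[Global inverse theorem]\label{global}
Let $0<\eps<1$ and $0<\delta\leq1/3$, and put $M'=C_\eps\log^{2+\eps}(1/\delta)$. Let $f:[N]\to\C$ be $1$-bounded with $\|f\|_{U^4}\geq\delta$. Then
\[ |\E_{n\in[N]}f(n)\overline{F(g(n)\Gamma)}|\geq e^{-M'} \]
for some degree $3$ polynomial nilsequence on a nilmanifold of dimension at most $M'$. The nilmanifold has a Mal'cev basis with structure constants in $\{0,\pm1,\pm2\}$, and $F$ has Lipschitz norm at most $1$.
\end{theorem}

The change of exponent from $1$ to $2$ cannot be avoided in the dimension. A counting argument, given in Appendix \ref{app}, shows the following.

\begin{proposition}[Necessity of the exponent $2$]\label{lower}
Let $\delta$ be small. Suppose that, for all $N$, every $1$-bounded $f:[N]\to\C$ with $\|f\|_{U^4}\geq\delta$ has correlation $\gg_\delta1$ with a degree $3$ nilsequence of complexity $O_\delta(1)$ and dimension at most $m$. Then $m\gg\log^2(1/\delta)$.
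\end{proposition}

Thus the infimum of the admissible exponents $C$ in Leng's theorem is exactly $2$.

\emph{Remark.} These results fall short of a polynomial inverse theorem in two respects. We do not remove the $\eps$. Nor do we decide whether the correlation in Theorem \ref{global} can be raised to $\exp(-O_\eps(\log^{1+\eps}(1/\delta)))$; the extra loss there is the density of the Bohr set. We prove nothing about $U^5$ or higher norms.

\section{An outline of the proof}

Until \S\ref{nil-sec}, $N$ is prime and $G=\Z/N\Z$. Let $f:G\to\C$ be $1$-bounded with $\|f\|_{U^4}\geq\delta$. Since $\|f\|_{U^4}^{16}=\E_{a,b}\|\Delta_a\Delta_bf\|_{U^2}^4$, there are a set $E_0\subseteq G^2$ of density $\delta^{O(1)}$ and a map $\phi:E_0\to G$ such that
\begin{equation}\label{start}
|\widehat{\Delta_a\Delta_bf}(\phi(a,b))|\geq\delta^{O(1)}\qquad\text{for }(a,b)\in E_0.
\end{equation}
We call $\phi(a,\cdot)$ a \emph{row} and $\phi(\cdot,b)$ a \emph{column}. By Raghavan's theorem, a typical row is often linear in the coordinates of a Bohr set, which depends on the row. We call such a system of coordinates a \emph{chart}.

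\begin{enumerate}
\item[\emph{Step 1}] (A common chart) We find one chart on which many rows are linear, up to major arc errors. The underlying linear algebra is that of Step 1 of \cite{gtz4}, which goes back to Furstenberg and Weiss. What is new is that adjoining the frequencies of two random rows has a reasonable chance of \emph{halving} the unexplained part of a given row. Only $O_\eps(\log\log(1/\delta))$ rows therefore have to be sampled.
\item[\emph{Step 2}] (Trilinearity) Once rows and columns are linear on the same chart, we show that $\phi$ comes from a trilinear form in the long directions of the chart. The argument resembles a low-degree test. It uses dependent random choice, self-correction in the manner of Blum, Luby and Rubinfeld \cite{blr}, and Hyers--Ulam stability.
\item[\emph{Step 3}] (Symmetry) The symmetry argument of Green and Tao \cite{gt-u3} produces a cubic phase on one translate of a Bohr set.
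\item[\emph{Step 4}] (Many translates) Applying Steps 1--3 to a dual function of $f$ spreads the conclusion over the translates of a single Bohr set.
\end{enumerate}

No earlier $U^4$ inverse theorem and no equidistribution theory on nilmanifolds is used.

\emph{Conventions on size.} Fix a small $\eps>0$. A quantity is \emph{low} if it is $O_\eps(\log^{1+O(\eps)}(1/\delta))$, and \emph{moderate} if it is at most the exponential of a low quantity. It is \emph{substantial} if its reciprocal is moderate. A subset of a finite set is \emph{dense} if its relative density is substantial. The implied constants deteriorate only a bounded number of times, and at the end we rescale $\eps$. If $D$ is low and $Q$ is moderate, then $(2D)^{O(D)}$, $Q^{O(\log 2D)}$ and
\[ Q^+:=\exp(C_\eps\log^{1+\eps}Q) \]
are moderate. On the other hand $Q^D$ need not be. We may therefore shrink a Bohr set by a moderate factor, but must not pay for its density.

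Theorem \ref{local} and Proposition \ref{one} below are trivial when $N$ is moderate, because the Bohr set can then be $\{0\}$. In proving them we assume that $N$ exceeds every moderate quantity that occurs.

\section{Charts and multilinear forms}

A \emph{normed lattice} is a free abelian group $\Lambda$ of rank $D$ with a norm on $\Lambda\otimes\R$. Write $B(\rho)=\{x\in\Lambda:\|x\|\leq\rho\}$. By volume packing, $B(t\rho)$ is covered by $(2t+1)^D$ translates of $B(\rho)$. We use this without comment.

\begin{lemma}[Reduced bases]\label{basis}
A normed lattice has a basis $v_1,\dots,v_D$ such that
\begin{enumerate}
\item[(i)] $\|\sum t_iv_i\|\geq(2D)^{-O(D)}\max_i|t_i|\|v_i\|$ for all real $t_i$;
\item[(ii)] the real ball of radius $\rho$ is covered by $(2D)^{O(D)}$ translates of the parallelepiped $\{\sum t_iv_i:0\leq t_i\leq\rho/(D\|v_i\|)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
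By the theorems of Minkowski and Mahler \cite[Chapter 3]{tv} there is a basis for which $\prod\|v_i\|$ times the volume of the unit ball is at most $(2D)^{O(D)}\covol\Lambda$. Then (i) is Cramer's rule. For (ii), tile space by the parallelepiped. The tiles that meet the ball lie in its double, so we may compare volumes.
\end{proof}

\begin{definition}[Charts]
For nonzero $\gamma\in G^D$, the \emph{chart} with frequencies $\gamma$ is the lattice
\[ \Lambda=\{x\in\R^D:x\equiv n\gamma/N\ (\operatorname{mod}\Z^D)\text{ for some }n\in G\} \]
with the supremum norm. The rule $\pi x=n$ defines a homomorphism $\pi:\Lambda\to G$ with kernel $\Z^D$. The \emph{lift} $\tilde n$ of $n$ is its preimage in $[-\frac12,\frac12)^D$. A \emph{window} is a ball $B(\rho)$ in a chart, with $\rho\leq1/100$.
\end{definition}

The map $\pi$ is a Freiman isomorphism from a window onto a Bohr set, so a real cubic polynomial on $\R^D$ gives a locally cubic map on that set. By the pigeonhole principle $|B(\rho)|\geq(\rho/2)^DN$.

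We \emph{extend} a chart by appending frequencies. Functions and forms are pulled back along the coordinate projection, which we leave out of the notation. The \emph{lift} of $x\in\Lambda$ to an extension is its preimage whose new coordinates lie in $[-\frac12,\frac12)$. Denominators are removed by the following observation.
\begin{equation}\label{divide}
\begin{minipage}{0.85\textwidth}
If $1\leq q<N$ and we append the frequencies $\gamma/q$, then every vector of norm less than $1/(q+1)$ in the extension has the form $(qx,x)$ with $x\in\Lambda$.
\end{minipage}
\end{equation}
Write $\widehat\Lambda=\operatorname{Hom}(\Lambda,\R/\Z)$, and regard $\xi\in G$ as the element $z\mapsto\xi\pi(z)/N$ of $\widehat\Lambda$. For $m\in\Z^D$, the frequency $\gamma\cdot m$ is then the map $z\mapsto m\cdot z$.

Let $k\in\{2,3\}$, let $T:\Lambda^k\to\R/\Z$ be multilinear, let $g:\Lambda\to\C$, and let $X_1,\dots,X_k\subseteq\Lambda$ be finite. Define
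\[ \Cor(g,T;X_1,\dots,X_k)=\sup\Big|\E_{x_i\in X_i}\,g(x_1+\dots+x_k)e(-T(x_1,\dots,x_k))\prod_{i=1}^kb_i\Big|, \]
where $b_i$ ranges over $1$-bounded functions of the variables other than $x_i$. If all the $X_i$ equal $X$ we write $\Cor_k(g,T;X)$.

\begin{lemma}[Localisation]\label{localise}
If $|X_i-Y_i|\leq K|X_i|$ for each $i$, then
\[ \Cor(g,T;X_1,\dots,X_k)\leq K^k\,\E_{y_i\in X_i-Y_i}\Cor\big(g(y_1+\dots+y_k+\cdot),T;Y_1,\dots,Y_k\big). \]
\end{lemma}

\begin{proof}
Write $x_i=y_i+z_i$ with $z_i\in Y_i$. The indicators $1_{X_i}(y_i+z_i)$, and the terms of $T(y_1+z_1,\dots,y_k+z_k)-T(z_1,\dots,z_k)$, can be absorbed into the $b_i$.
\end{proof}

\begin{definition}[Major forms]
A $k$-linear form $T:\Lambda^k\to\R/\Z$ on a normed lattice, $k\geq1$, is \emph{$Q$-major} if there is a positive integer $q\leq Q$, called a \emph{denominator}, such that
\[ \|qT(x_1,\dots,x_k)\|_{\R/\Z}\leq Q\|x_1\|\cdots\|x_k\|\qquad\text{for all }x_i\in B(1/Q). \]
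\end{definition}

The sum of two $Q$-major forms is $2Q^2$-major. If $mT$ is $Q$-major then $T$ is $mQ$-major. In the next lemma it is important that the exponent does not depend on $D$.

\begin{lemma}[Weyl's inequality]\label{weyl}
Let $\Lambda$ be a normed lattice of rank $D$, let $k\in\{2,3\}$ and let $Q\geq2^{D+1}$. If $\Cor_k(1,T;B(1))\geq1/Q$, then $T$ is $Q^{O(1)}$-major.
\end{lemma}

\begin{proof}
Take nonzero $h_1,\dots,h_k\in B(Q^{-C})$ with $C$ large. Put $H_i=\lfloor1/\|h_i\|\rfloor$ and $\theta=T(h_1,\dots,h_k)$. Localise to the progressions $\{th_i:t\in[H_i]\}$, remove the $b_i$ by $k$ applications of Cauchy--Schwarz, and sum a geometric series. We find that $\|\theta s_1\cdots s_{k-1}\|_{\R/\Z}\leq Q^{O(1)}/H_k$ for a proportion $Q^{-O(1)}$ of the tuples with $s_i\in[H_i]$.

Vinogradov's lemma \cite[Lemma 3.2]{gt-nil} says that if $\|\alpha s\|_{\R/\Z}\leq\kappa\leq\eta/4$ for at least $\eta H\geq2$ values $s\in[H]$, where $\eta<1/2$, then $\|q\alpha\|_{\R/\Z}\leq\kappa\eta^{-O(1)}/H$ for some positive $q\leq\eta^{-O(1)}$. Apply it $k-1$ times, fixing a popular denominator in between. We obtain a large $Q_1=Q^{O(1)}$ such that, for all $h_i\in B(1/Q_1)$, the value $T(h_1,\dots,h_k)$ is within $Q_1\prod\|h_i\|$ of a rational $r(h_1,\dots,h_k)\in\R/\Z$ of order at most $Q_1$. On $B(Q_1^{-5})$ this rational is unique, and it is additive in each variable as long as the arguments stay in that ball.

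Let $q$ be the least common multiple of the orders of the values of $r$ on $B(Q_1^{-6})^k$. It suffices to show that $q\leq Q_1^9$. If not, some product $q'$ of prime powers exactly dividing $q$ satisfies $Q_1^8<q'\leq Q_1^9$. For each of these prime powers, of which there are fewer than $Q_1$, choose a tuple at which it divides the order of $r$. Independently for each $i$, let $h_i$ be a random subset sum of the $i$th entries of these tuples. By multilinearity each of the prime powers divides the order of $r(h_1,\dots,h_k)$ with probability at least $2^{-k}$. That order is therefore sometimes at least $(q')^{1/8}>Q_1$, a contradiction.
\end{proof}

\section{Approximate homomorphisms}

We quote two results. The first is \cite[Proposition 6.1]{gowers}.

\begin{lemma}[Gowers]\label{gowers-lem}
Let $p$ be prime, $Q\geq2$, and $g:\Z/p\Z\to\C$ be $1$-bounded. If $|\widehat{\Delta_hg}(\psi(h))|\geq1/Q$ for all $h$ in a set of size at least $p/Q$, then $\psi$ respects at least $Q^{-O(1)}p^3$ additive quadruples in that set.
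\end{lemma}

A \emph{convex progression} of dimension $d$ in an abelian group is a set $\Phi(B(1))$, where $\Phi$ is a homomorphism from a normed lattice of rank $d$.

\begin{theorem}[Raghavan \cite{raghavan}]\label{rag}
Let $A$ be a finite subset of an abelian group with $|A+A|\leq K|A|$, and put $r=C_\eps\log^{1+\eps}(2K)$. Then $A$ is covered by at most $e^r$ translates of a set $P+H$ of size at most $e^r|A|$, where $H$ is a finite subgroup and $P$ is a convex progression of dimension at most $r$.
\end{theorem}

\begin{lemma}\label{freiman}
Let $p$ be prime and $Q\geq3$. Let $\psi$ map a subset of $\Z/p\Z$ to an abelian group $A$, and suppose that it respects at least $p^3/Q$ additive quadruples. Then there are a chart $\Lambda$ over $\Z/p\Z$ of dimension at most $\log Q^+$, a homomorphism $\ell:\Lambda\to A$ and $c\in A$ such that $\psi(x)=\ell(\tilde x)+c$ for at least $p/Q^+$ values of $x$.
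\end{lemma}

\begin{proof}
Let $\pi$ be the first projection of $\Z/p\Z\times A$. By the Balog--Szemer\'edi--Gowers theorem \cite[\S2.5]{tv} and Theorem \ref{rag}, a translate of some $P+H$ of size at most $Q^+p$ contains $p/Q^+$ points of the graph of $\psi$. Hence $H_0=H\cap\ker\pi$ has at most $Q^+$ elements. If $H\neq H_0$, adjoin to $P$ a generator of $H$ modulo $H_0$, with coefficient in $[-p,p]$. Then pigeonhole over $H_0$. We obtain a convex progression $P=\Phi(B(1))$, of dimension $d\leq\log Q^+$ and size at most $Q^+p$, a translate of which contains $p/Q^+$ points of the graph.

We may assume that it contains at least two points, so that $\pi\Phi$ is onto. Take a reduced basis $k_1,\dots,k_d$ of the kernel of $\pi\Phi$. In these coordinates the kernel is $\Z^d$, and the domain of $\Phi$ is a chart with projection $\pi\Phi$. We continue to write $\|\cdot\|$ and $B$ for the original norm and its balls. By Lemma \ref{basis}(ii), at least $p/Q^+$ points of the graph have the form $z_0+\Phi(t)$ with $|t_i|\leq1/(d\|k_i\|)$.

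Write $t=t'+n$ with $t'\in[-\frac12,\frac12)^d$ and $n\in\Z^d$. Then $|n_i|\leq2|t_i|$, so $\|n\|\leq2$. As $\pi\Phi(n)=0$, the number of possible values of $\Phi(n)$ is at most
\[ |\Phi(B(3))|/|\pi P|\leq7^d|P|/|\pi P|\leq Q^+. \]
Fix a popular one, and let $\ell$ be the second coordinate of $\Phi$. Then $\psi(\pi z_0+x)-\ell(\tilde x)$ is constant for $p/Q^+$ values of $x$. The lift of $\pi z_0+x$ differs from $\tilde x$ by one of $3^d$ vectors, and a last use of the pigeonhole principle finishes the proof.
\end{proof}

A \emph{box} in a lattice is a set $\{\sum x_iv_i:0\leq x_i\leq L_i\}$, where the $v_i$ form a basis and the $L_i\geq0$ are integers.

\begin{lemma}\label{freiman-box}
Let $\Omega\subseteq B(D)$ be a box in a chart $\Lambda$ of dimension $D$, and let $Q\geq2^{D+1}$. Let $\psi$ map a subset of $\Omega$ to an abelian group $A$, and suppose that it respects at least $|\Omega|^3/Q$ additive quadruples. Then there are an extension $\Lambda'$ of $\Lambda$ by at most $\log Q^+$ frequencies, a homomorphism $\ell:\Lambda'\to A$ and $c\in A$ such that $\psi(x)=\ell(x')+c$ for at least $|\Omega|/Q^+$ values of $x$. Here $x'$ is the lift of $x$ to $\Lambda'$.
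\end{lemma}

\begin{proof}
Expansion in a mixed base gives a homomorphism $j:\Lambda\to\Z/p\Z$, with $p\leq2^{O(D)}|\Omega|$ prime, which is a Freiman isomorphism on $\Omega$. Lemma \ref{freiman}, applied with $\eps/2$ for $\eps$, gives a chart $\Lambda_1\subseteq\R^d$ over $\Z/p\Z$ and a homomorphism $\ell_1:\Lambda_1\to A$.

Since $\Lambda$ is free, $j$ lifts to a homomorphism $\Lambda\to\Lambda_1$, given by a real $d\times D$ matrix $\Theta$. Let $J$ be the matrix of integer parts of its entries, and append the frequencies $J\gamma$ to those of $\Lambda$. For $x'=(x,x'')\in\Lambda'$ we have $Jx-x''\in\Z^d$. Hence $\Theta'x'=(\Theta-J)x+x''$ is another homomorphism into $\Lambda_1$ lifting $j$. It has norm at most $D^2+1$ at the lift of any $x\in\Omega$. So it differs from the lift of $j(x)$ by one of $(2D^2+4)^d\leq Q^+$ integer vectors. Fix a popular vector and take $\ell=\ell_1\Theta'$.
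\end{proof}

\section{Step 1: A common chart for the rows}

An \emph{affine} map is a homomorphism plus a constant.

\begin{proposition}[\emph{Step 1}]\label{step1}
Let $E\subseteq E_0$ be dense in $G^2$. Then there are a dense set $E'\subseteq E$, a chart $\Lambda$ of low dimension, a moderate $Q$, and affine maps $B_a:\Lambda\to\widehat\Lambda$, such that $\phi(a,b)-B_a(\tilde b)$ is $Q$-major for all $(a,b)\in E'$.
\end{proposition}

The \emph{height} $H(U)$ of a rational subspace $U\subseteq\R^n$ is the Euclidean covolume of $U\cap\Z^n$ in $U$. Sublattices of $\Z^n$ have covolume at least $1$, and they satisfy
\begin{equation}\label{heights}
\covol(\Lambda_1+\Lambda_2)\covol(\Lambda_1\cap\Lambda_2)\leq\covol(\Lambda_1)\covol(\Lambda_2).
\end{equation}
This is the standard inequality behind the calculus of heights \cite[Chapter I]{schmidt}. By the Cauchy--Binet formula, the maximal minors of a basis of $U\cap\Z^n$ have modulus at most $H(U)$.

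\begin{proof}[Proof of Proposition \ref{step1}]
\emph{Good quadruples.} Apply Lemmas \ref{gowers-lem} and \ref{freiman} to each dense row of $E$. After shrinking $E$, every nonempty row is dense and satisfies
\[ \phi(a,b)=\ell_a(\tilde b^{\,a})+c_a. \]
Here $\tilde b^{\,a}$ is the lift of $b$ to a chart $\Lambda_a$, and $\ell_a:\Lambda_a\to G$ is a homomorphism. By padding with zeros we may assume that the frequencies $\alpha_a$ of $\Lambda_a$ lie in $G^d$ for a single low $d$. Define $\beta_a\in G^d$ by $\ell_a(k)=\beta_a\cdot k$ for $k\in\Z^d$. For an empty row put $\alpha_a=\beta_a=0$.

Call a quadruple $a_1+a_2=a_3+a_4$ \emph{good} if it is respected by at least $N/Q_0$ columns of $\phi|_E$. Apply Lemma \ref{gowers-lem} to the dense columns and double count. For a suitable moderate $Q_0$, there is a dense set $A\subseteq G$ such that each $a\in A$ is the first entry of at least $N^2/Q_0$ good quadruples.

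Fix a good quadruple, and let $\Lambda_*\subseteq(\R^d)^4$ be the chart with frequencies $(\alpha_{a_1},\dots,\alpha_{a_4})$. The homomorphism
\[ \ell_*(x_1,\dots,x_4)=\ell_{a_1}(x_1)+\ell_{a_2}(x_2)-\ell_{a_3}(x_3)-\ell_{a_4}(x_4) \]
is constant on at least $N/Q_0$ lifts. Let $\Lambda_{**}$ be the lattice generated by their differences, and let $W$ be its real span. This lattice is generated by vectors in $B(1)$ and has at least $N/Q_0$ points there. By volume packing, $\covol\Lambda_{**}\leq Q_1/N$ with $Q_1=(2d)^{O(d)}Q_0$. On the other hand $\covol(\Lambda_*\cap W)=H(W)/N$. So both $H(W)$ and the index of $\Lambda_{**}$ in $\Lambda_*\cap W$ are at most $Q_1$. Since $Q_1<N$ and $N$ is prime, $\ell_*$ vanishes on all of $\Lambda_*\cap W$.

Put
\[ U=\{(k,k'):(k,0,0,k')\in W\},\qquad V=\{k:(k,k')\in U\text{ for some }k'\}. \]
The subspace $V\subseteq\R^d$ has two properties.
\begin{enumerate}
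\item[(I)] $G$ can be partitioned into at most $5^{4d}Q_0$ classes such that the following holds. Let $(n_b)$ be integers supported on one class, with $\sum n_b=0$ and $\sum n_b\tilde b^{\,a_2}=\sum n_b\tilde b^{\,a_3}=0$. Then $\sum n_b\tilde b^{\,a_1}\in V$.
\item[(II)] $V$ is the first projection of $U$, where $H(U)\leq Q_1$ and $\beta_{a_1}\cdot k=\beta_{a_4}\cdot k'$ for all integer vectors $(k,k')\in U$.
\end{enumerate}
For (I), classify $b$ by the coset of $W$ containing its lift to $\Lambda_*$. Each such coset contains at least $N/Q_0$ of the at most $5^{4d}N$ points of $B(2)$. Property (II) follows from \eqref{heights} and the vanishing of $\ell_*$.

The point is that (I) involves only the frequencies of $a_1,a_2,a_3$, and (II) only those of $a_1,a_4$. Both the pair $(a_2,a_3)$ and the single element $a_4$ can be guessed without knowing $a_1$.

\emph{Halving.} Let $J=\lfloor\log_2d\rfloor+1$, and choose $r_1,r_1',\dots,r_J,r_J'\in G$ independently and uniformly at random. Fix $a\in A$. We run a process with $J$ rounds on a pair of subspaces $K,S\subseteq\R^d$, starting from $K=\R^d$ and $S=0$. Two moves are allowed in round $j$, each using a good quadruple with $a_1=a$.
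\begin{itemize}
\item If $(a_2,a_3)=(r_j,r_j')$, we may replace $K$ by $K\cap V$.
\item If $a_4=r_j$, we may replace $S$ by $S+V$.
\end{itemize}
For any subspace $V$,
\[ \dim\frac{(K\cap V)+S}{S}+\dim\frac{K+S+V}{S+V}\leq\dim\frac{K+S}{S}, \]
because the second quotient is an image of $(K+S)/((K\cap V)+S)$. So for every good quadruple, one of the two moves would at least halve $\dim((K+S)/S)$. The same type of move does so for at least $N^2/2Q_0$ quadruples. Whatever happened in the earlier rounds, such a move is therefore available with probability at least $1/2Q_0$. With probability at least $(2Q_0)^{-J}$ we finish with $K\subseteq S$.

This probability is substantial. We can thus fix the $r_j$ and $r_j'$ so that the process finishes with $K\subseteq S$ for a dense set of $a$. Let $\Lambda$ be the chart whose frequency vector $\gamma$ lists $1$ and all the $\alpha_{r_j}$, $\alpha_{r_j'}$ and $\beta_{r_j}$. Its dimension $D=3Jd+1$ is low.

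\emph{Construction of $B_a$.} Fix a successful $a$. Refine the partitions in (I) for all moves of the first type. We get a dense subset $Y$ of row $a$ such that, for integers $(n_b)_{b\in Y}$,
\begin{equation}\label{kernel}
\sum n_b=0\ \text{ and }\ \sum n_b\tilde b=0\text{ in }\Lambda\quad\Longrightarrow\quad\sum n_b\tilde b^{\,a}\in K\cap\Z^d.
\end{equation}

For a move of the second type in round $j$, embed $U$ in $\R^d\times\R^D$, using the coordinates in which $\gamma$ lists $\beta_{r_j}$. Let $U^*$ be the sum of these spaces. Its first projection is $S$. By \eqref{heights}, $H(U^*)\leq Q_1^J$, and the integer points of the summands generate a subgroup of index at most $Q_1^J<N$ in $U^*\cap\Z^{d+D}$. Therefore $\beta_a\cdot k=\gamma\cdot m$ for all integer vectors $(k,m)\in U^*$.

Choose a maximal set of the first $d$ coordinates that is linearly independent on $U^*$, and complete it by further coordinates to a coordinate system on $U^*$. Set these further coordinates to zero and apply Cramer's rule. This gives a positive integer $q\leq Q_1^J$ and an integer matrix $\nu$, with entries bounded by $Q_1^J$, such that $(qk,\nu k)\in U^*$ for all $k\in S$. Hence
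\begin{equation}\label{range}
q\ell_a(k)=\gamma\cdot\nu k\qquad\text{for }k\in S\cap\Z^d.
\end{equation}

For $b\in Y$ define $\chi_b\in\widehat\Lambda$ by
\[ \chi_b(z)=q\phi(a,b)\pi(z)/N-(\nu\tilde b^{\,a})\cdot z. \]
Since $K\subseteq S$, \eqref{kernel} and \eqref{range} show that $\sum n_b\chi_b=0$ whenever $\sum n_b(1,\tilde b)=0$ in $\Z\times\Lambda$. The group $\widehat\Lambda$ is divisible, so $(1,\tilde b)\mapsto\chi_b$ extends to a homomorphism on the free group $\Z\times\Lambda$, and this homomorphism can be divided by $q$. We obtain an affine map $B_a$ with $qB_a(\tilde b)=\chi_b$ for $b\in Y$. Then $q(\phi(a,b)-B_a(\tilde b))$ is the map $z\mapsto(\nu\tilde b^{\,a})\cdot z$, whose coefficients are moderate. Let $E'$ consist of these pairs $(a,b)$.
\end{proof}

\section{Step 2: Trilinearity}

For $n\in G$, let $f_n$ be the function $x\mapsto f(n+\pi x)$ on the chart under discussion.

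\begin{proposition}[\emph{Step 2}]\label{step2}
There are a window $\W$ of low dimension and substantial radius, a trilinear form $T$ on its chart, and $n\in G$, such that $\Cor_3(f_n,T;\W)$ is substantial.
\end{proposition}

The proof occupies this section. The linear part of $B_a$ lies in a torus of dimension $D^2$, and it will turn out to be additive in $a$ up to major errors. Rounding away these errors before using Theorem \ref{rag} would cost a factor $2^{D^2}$. We use the columns to remove them exactly.

\emph{Long directions.} Apply Proposition \ref{step1} to $E_0$. Apply it again, with rows and columns interchanged, to the resulting set, and concatenate the two charts. We obtain a chart $\Lambda$ of low dimension $D$, affine maps $B_a,B_b':\Lambda\to\widehat\Lambda$, a moderate $Q$, and a set $E\subseteq E_0$ with $|E|\geq N^2/Q$, such that
\begin{equation}\label{both}
\phi(a,b)-B_a(\tilde b)\quad\text{and}\quad B_a(\tilde b)-B_b'(\tilde a)\quad\text{are $Q$-major for }(a,b)\in E.
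\end{equation}
We may assume that $Q\geq(2D)^{CD}$ for a large constant $C$.

Let $C_0$ be an absolute constant, to be chosen last. \emph{All exponents written as $O(1)$ in this section are independent of $C_0$.} Take a reduced basis of $\Lambda$, and let $\Lambda_0$ be generated by those $v_i$ with $\|v_i\|\leq Q^{-C_0}$. By Lemma \ref{basis}(i), $B(Q^{-C_0-1})\subseteq\Lambda_0$. If $\Lambda_0=0$ then this ball is $\{0\}$ and the proposition is trivial. Otherwise put $L_i=\lfloor1/\|v_i\|\rfloor$ and give $\Lambda_0$ the norm $|\sum x_iv_i|=\max|x_i|/L_i$. This is within a factor $Q$ of $\|\cdot\|$. Write $\Omega(t)=\{x\in\Lambda_0:|x|\leq t\}$ and $\Omega=\Omega(1)$.

Given $x_0,y_0\in\Lambda$, say that $y\in\Omega$ is a \emph{neighbour} of $x\in\Omega$ if $(x_0+x,y_0+y)=(\tilde a,\tilde b)$ for some $(a,b)\in E$. By averaging over $B(D+1)$, we can fix $x_0$ and $y_0$ so that this bipartite graph has density at least $Q^{-O(1)}$. Let $\mathcal T$ be the divisible group of bilinear forms $\Lambda_0^2\to\R/\Z$. If $x_0+x=\tilde a$ and $x$ has a neighbour, let $S_x\in\mathcal T$ be the restriction of the linear part of $B_a$.

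Write $S\approx S'$ if $S-S'$ is $Q^{O(1)}$-major. We shall only combine boundedly many such relations. Give real bilinear forms on $\Lambda_0$ the norm $\max L_jL_k|R(v_j,v_k)|$. Since $C_0$ is large, evaluation at the basis vectors shows the following.
\begin{equation}\label{split}
\begin{minipage}{0.85\textwidth}
$S\approx0$ if and only if $S$ is the sum of an element of $\mathcal T$ of order $Q^{O(1)}$ and a real form of norm $Q^{O(1)}$. The real form is uniquely determined.
\end{minipage}
\end{equation}
We call it the \emph{real part} of $S$.

\begin{lemma}\label{relation}
Suppose that $x_1,\dots,x_6\in\Omega$ have at least $Q^{-O(1)}|\Omega|$ common neighbours. Let $m_i$ be integers of size at most $Q^{O(1)}$ with $\sum m_i=0$ and $\sum m_ix_i=0$. Then $\sum m_iS_{x_i}\approx0$.
\end{lemma}

\begin{proof}
Put $S=\sum m_iS_{x_i}$. Since $B_b'$ is affine, $\sum m_iB_b'(x_0+x_i)=0$. By \eqref{both} there is a fixed $\theta\in\widehat{\Lambda_0}$ such that $\theta+S(y,\cdot)$ is $Q^{O(1)}$-major for every common neighbour $y$. Fix a popular denominator $q$. For a suitable $\sigma=Q^{-O(1)}$ we have $\operatorname{Re}e(q\theta(z)+qS(y,z))\geq1/2$ for all $z\in\Omega(\sigma)$ and for $Q^{-O(1)}|\Omega|$ values of $y$. By Lemma \ref{localise}, $\Cor_2(1,qS;\Omega(\sigma))\geq Q^{-O(1)}$. Now apply Lemma \ref{weyl} with the norm $|\cdot|/\sigma$.
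\end{proof}

The freedom to use large coefficients $m_i$ lets us extend $x\mapsto S_x$ to an entire box.

\begin{lemma}\label{extension}
There are $\tau'=Q^{-O(1)}$ and $F:\Omega(\tau')\to\mathcal T$, with $F(0)=0$, such that
\begin{enumerate}
\item[(i)] $F(h+h')\approx F(h)+F(h')$ whenever $h,h',h+h'\in\Omega(\tau')$;
\item[(ii)] for some $x_*\in\Omega$ and a proportion $Q^{-O(1)}$ of $h\in\Omega(\tau')$, the point $x_*+h$ has at least $Q^{-O(1)}|\Omega|$ neighbours and $S_{x_*+h}-S_{x_*}\approx F(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X_y$ be the set of $x$ having $y$ as a neighbour. For some $\eta=Q^{-O(1)}$, at least $\eta|\Omega|$ points $y$ are \emph{rich}, in the sense that $|X_y|\geq\eta|\Omega|$. Put $M_0=\lceil2^{D+1}/\eta\rceil$, $\tau=1/4M_0$ and $\tau'=\tau/100D$.

Let $y$ be rich and $h\in\Omega(4\tau)$. The sets $X_y-mh$ with $0\leq m\leq M_0$ lie in $\Omega(2)$, and their sizes sum to at least $2|\Omega(2)|$. Hence a proportion at least $1/(2M_0+2)^2$ of the pairs $(x,m)\in\Omega\times[M_0]$ satisfy $x,x+mh\in X_y$.

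Choose a rich $y_*$ uniformly at random. Then, independently for each $h\in\Omega(4\tau)$, choose such a pair $(x_h,m_h)$ for $y_*$ uniformly at random. Choose $F_0(h)\in\mathcal T$ with
\[ m_hF_0(h)=S_{x_h+m_hh}-S_{x_h}. \]
Call $x_h$ and $x_h+m_hh$ the \emph{witnesses} of $h$. Let $\eta'>0$. We define two kinds of bad pair.
\begin{itemize}
\item A pair $(h,h')\in\Omega(2\tau)^2$ is bad if the witnesses of $h$, $h'$ and $h+h'$ have fewer than $\eta'|\Omega|$ common neighbours.
\item A pair $(x,h)\in\Omega\times\Omega(\tau')$ is bad if $x,x+h\in X_{y_*}$, and these two points together with the witnesses of $h$ have fewer than $\eta'|\Omega|$ common neighbours.
\end{itemize}
The joint law of $y_*$ and the at most three relevant pairs $(x_h,m_h)$ is bounded by $Q^{O(1)}$ times the uniform law. In both cases $y_*$ is itself a common neighbour. So any given pair is bad with probability at most $Q^{O(1)}\eta'$.

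Let $\kappa=Q^{-C_1}$, with $C_1$ a large constant. Taking $\eta'=Q^{-O(1)}\kappa$, we can fix our choices so that at most a proportion $\kappa$ of the pairs of either kind are bad. Apply Lemma \ref{relation} after clearing the denominators $m_h$. For pairs that are not bad we get
\begin{align}
F_0(h+h')&\approx F_0(h)+F_0(h'),\label{add}\\
S_{x+h}-S_x&\approx F_0(h)\qquad\text{if }x,x+h\in X_{y_*}.\label{link}
\end{align}

We now correct $F_0$. Let $h\in\Omega(\tau')$ be arbitrary, and let $z,z'$ be uniform in $\Omega(\tau)$. Applying \eqref{add} to $(z+h,z')$ and to $(z,z'+h)$, we see that
\[ F_0(z+h)-F_0(z)\approx F_0(z'+h)-F_0(z') \]
with probability at least $0.99$. Fix a suitable $z'$ and call the right-hand side $F(h)$. Then $F(0)=0$, and $F(h)\approx F_0(z+h)-F_0(z)$ for at least $99\%$ of $z\in\Omega(\tau)$. Translation by an element of $\Omega(\tau')$ moves at most $1\%$ of $\Omega(\tau)$ outside itself. So, given $h$ and $h'$, there is a $z$ for which this relation holds at all of $(z,h)$, $(z+h,h')$ and $(z,h+h')$. This proves (i).

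By \eqref{add} again, $F(h)\approx F_0(h)$ for all but a proportion $(2D)^{O(D)}\kappa$ of $h\in\Omega(\tau')$. Cauchy--Schwarz, applied to the intersections of $X_{y_*}$ with translates of $\Omega(\tau'/2)$, shows that $x,x+h\in X_{y_*}$ for a proportion at least $2^{-O(D)}\eta^2$ of $(x,h)\in\Omega\times\Omega(\tau')$. If $C_1$ is large, at least half of these pairs are not bad and have $F(h)\approx F_0(h)$. Fix a popular $x=x_*$ and use \eqref{link} to get (ii).
\end{proof}

Change the signs of the $v_i$ so that a proportion at least $2^{-D}$ of the $h$ in (ii) lie in the box $\Omega^+$ consisting of the elements of $\Omega(\tau')$ with nonnegative coordinates.

\begin{lemma}\label{exact}
There is $F_1:\Omega^+\to\mathcal T$ with $F_1\approx F$ such that $F_1(h+h')-F_1(h)-F_1(h')$ has finite order, at most $Q^{O(1)}$, whenever $h,h',h+h'\in\Omega^+$.
\end{lemma}

\begin{proof}
Let $c(h,h')$ be the real part of $F(h+h')-F(h)-F(h')$, and let $\Delta=Q^{O(1)}$ bound its norm. By the uniqueness in \eqref{split}, $c$ is symmetric, $c(h,0)=0$, and
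\[ c(h,h')+c(h+h',h'')=c(h',h'')+c(h,h'+h''). \]
Thus the operation $(h,R)*(h',R')=(h+h',R+R'+c(h,h'))$ is commutative and associative as long as the first coordinate stays in $\Omega^+$. For $h=\sum h_iv_i$, define $u(h)$ by $\prod_i(v_i,0)^{*h_i}=(h,u(h))$. Then
\[ u(h+h')-u(h)-u(h')=c(h,h'). \]

After subtracting a linear map from $u$, we may assume that $u(L_i'v_i)=0$ for each $i$, where $L_i'$ is the $i$th side of $\Omega^+$. Let $\mu$ be the largest norm of $u(tv_i)$ for $0\leq t\leq L_i'$, attained at $t_0$. One of $t_0$ and $L_i'-t_0$, say $t$, is at most $L_i'/2$, and $u(tv_i)$ has norm at least $\mu-\Delta$. Considering $u(2tv_i)$ gives $\mu\geq2(\mu-\Delta)-\Delta$, so $\mu\leq3\Delta$. It follows that $u$ has norm at most $4D\Delta$ throughout $\Omega^+$. Take $F_1=F-u$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step2}]
Let $X\subseteq\Omega^+$ be the set of $h$ as in Lemma \ref{extension}(ii). It contains $Q^{-O(1)}|\Omega^+|^3$ additive quadruples. On each of them the alternating sum of $F_1$ has order at most $Q^{O(1)}$. So for some $q\leq Q^{O(1)}$, the map $qF_1$ respects $Q^{-O(1)}|\Omega^+|^3$ of them \emph{exactly}.

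Apply Lemma \ref{freiman-box} to $qF_1|_X$, and divide the resulting homomorphism and constant by $q$. We get an extension $\Lambda'$ of low dimension, a homomorphism $T:\Lambda'\to\mathcal T$ and $S_*\in\mathcal T$ such that
\[ S_{x_*+h}\approx T(h')+S_* \]
for a dense set of $h\in X$. Here $h'$ is the lift of $h$. We regard $T$ as a trilinear form, extended by zero on the basis vectors outside $\Lambda_0$.

Put $a=\pi(x_0+x_*+h)$ and $b=\pi(y_0+y)$. By \eqref{both} and \eqref{split}, there is a dense set of $(h,y)\in\Omega^+\times\Omega$ for which $(a,b)\in E$ and the map
\begin{equation}\label{error}
z\mapsto\phi(a,b)\pi(z)/N-B_a(y_0)(z)-S_*(y,z)-T(h',y,z)
\end{equation}
on $\Lambda_0$ is $Q^{O(1)}$-major. We may assume that it has a fixed denominator $q_1$. Append to $\Lambda'$ the frequencies of $\Lambda$ divided by $q_1$. By \eqref{divide}, the new chart has a window $\W$ of substantial radius which projects into $\Omega(\tau')$, and on which \eqref{error} is negligible compared with the right-hand side of \eqref{start}.

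In the Fourier coefficient \eqref{start}, replace the variable $n$ by $n+\pi z$ and average over $z\in\W$. Then average over $(h,y)$ and fix a suitable $n$. We find that
\[ \E_{h\in\Omega^+,\,y\in\Omega}\big|\E_{z\in\W}\Delta_a\Delta_bf(n+\pi z)\,e\big(-B_a(y_0)(z)-S_*(y,z)-T(h',y,z)\big)\big| \]
is substantial, where we take $B_a=0$ if it is undefined. Apart from $f(n+a+b+\pi z)$ and $e(-T)$, each factor is independent of $h$ or of $y$. So $\Cor(f_{n'},T;X_1,X_2,\W)$ is substantial for some $n'$, where $X_1$ and $X_2$ are the lifts of $\Omega^+$ and $\Omega$ to the final chart. If that chart has dimension $D'$, then $|X_i-\W|\leq2^{O(D')}|X_i|$. Lemma \ref{localise} completes the proof.
\end{proof}

\section{Step 3: The symmetry argument}

\begin{lemma}[Integration]\label{symmetry}
Let $k\in\{2,3\}$, let $\W=B(\rho)$ be a window with frequencies $\gamma\in G^D$, and let $Q\geq2^{D+1}$ be moderate. Suppose that $g$ is $1$-bounded and $\Cor_k(g,T;\W)\geq1/Q$. Then there are a positive integer $q\leq Q^{O(1)}$ and a real polynomial $P$ of degree at most $k$ with the following property. For every window $\W'$ with frequencies $(\gamma,\gamma/q)$ and radius at most $\rho Q^{-C}$, where $C$ is an absolute constant,
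\[ \E_{y_1,\dots,y_k\in B(2\rho)}\Cor_k\big(g(y_1+\dots+y_k+\cdot)e(-P),0;\W'\big)\geq Q^{-O(1)}. \]
\end{lemma}

\begin{proof}
We begin with the bilinear computation of \cite{gt-u3}. Suppose that
\[ |\E_{x,y\in\W}\,g_1(x+y)b(x)b'(y)e(-\beta(x,y))|=\eta, \]
with all three functions $1$-bounded. We may take $g_1$ to be supported on $B(2\rho)$. By Cauchy--Schwarz,
\[ \sum_{x\in\Lambda}\sum_{y,y'\in\W}g_1(x+y)\overline{g_1(x+y')}b'(y)\overline{b'(y')}e(-\beta(x,y-y'))\geq\eta^2|\W|^3. \]
Substitute $z=x+y+y'$, which lies in $B(3\rho)$, and fix a suitable $z$. For some $1$-bounded $c,c'$ we obtain
\[ |\E_{y,y'\in\W}\,c(y)c'(y')e(\beta(y',y)-\beta(y,y'))|\geq7^{-D}\eta^2. \]

If $k=2$, apply this with $\beta=T$. If $k=3$, first remove $b_3$ by Cauchy--Schwarz, which duplicates $x_3$. Apply the computation with $\beta=T(\cdot,\cdot,x_3-x_3')$ for each pair $x_3,x_3'$, average, and fix $x_3'$. In either case $\Cor_k(1,T-T^\sigma;\W)\geq Q^{-O(1)}$, where $\sigma$ interchanges the first two variables. The same holds for any transposition. By Lemma \ref{weyl}, the forms $T-T^\sigma$ are $Q^{O(1)}$-major in the norm $\|\cdot\|/\rho$, for all permutations $\sigma$ and with a common denominator $q_0$.

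Put $q=6q_0$. Lift $T$ to a real form and let $P(x)=T(x,\dots,x)/k!$. Then $P(x_1+\dots+x_k)$ equals $\frac1{k!}\sum_\sigma T^\sigma(x_1,\dots,x_k)$ plus terms which each omit a variable. By \eqref{divide}, the form $\frac1{k!}\sum_\sigma(T-T^\sigma)$ is within $Q^{O(1)-C}$ of an integer on $\W'$. The result now follows from Lemma \ref{localise}.
\end{proof}

We shall also use a consequence of Parseval's identity on $\Lambda$. If $\W=B(\rho)$ and $w$ is a finitely supported function equal to $1$ on $B(2\rho)$, then
\begin{equation}\label{fourier}
\Cor_2(g,0;\W)=\Cor_2(wg,0;\W)\leq\frac1{|\W|}\sup_{\theta\in\widehat\Lambda}\Big|\sum_{x\in\Lambda}w(x)g(x)e(-\theta(x))\Big|.
\end{equation}
One such function is $w_\rho(x)=\min(1,\max(0,3-\|x\|/\rho))$.

\begin{proposition}[\emph{Step 3}]\label{one}
Let $f:G\to\C$ be $1$-bounded with $\|f\|_{U^4}\geq\delta$. Then there are a window $B(\rho)\subseteq\Lambda$ of low dimension and substantial radius, $n\in G$, and a real polynomial $P$ of degree at most $3$, such that
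\begin{equation}\label{one-eq}
\frac1{|B(\rho)|}\Big|\sum_{x\in\Lambda}w_\rho(x)f(n+\pi x)e(-P(x))\Big|
\end{equation}
is substantial.
\end{proposition}

\begin{proof}
Proposition \ref{step2} and Lemma \ref{symmetry} give a window $\W=B(\rho)$, of low dimension $D$ and substantial radius, such that $\Cor_3(g,0;\W)$ is substantial. Here $g=f_ne(-P)$ with $P$ cubic. It remains to prove a local $U^3$ inverse theorem for $g$.

Take a reduced basis, and let $\Omega$ be the box with sides $\lfloor\rho/(D\|v_i\|)\rfloor$. We write $m\Omega$ for its $m$-fold sumset. By Lemma \ref{basis}, $\W$ is covered by moderately many translates of $\Omega$, and $B(\rho_0)\subseteq\Omega-\Omega\subseteq\W$ for a substantial $\rho_0$. After translating $g$ we may therefore assume that $\Cor_3(g,0;\Omega)$ is substantial. Put
\[ w(x)=\max(0,1-\operatorname{dist}(x,3\Omega)/\rho_0). \]
This function equals $1$ on $3\Omega$, vanishes on $\Lambda\setminus(4\Omega-\Omega)$, and has a moderate Lipschitz constant.

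Choose a prime $p\leq2^{O(D)}|\Omega|$ and a homomorphism $j:\Lambda\to\Z/p\Z$ which is injective on $20\Omega-20\Omega$. Transport $wg$ to $\Z/p\Z$ by $j$. By three applications of Cauchy--Schwarz, the resulting function has substantial $U^3$-norm. So for a dense set of $h\in5\Omega-5\Omega$ there is $\psi(h)\in\Z/p\Z$ such that
\[ \frac1{|\Omega|}\Big|\sum_x(wg)(x+h)\overline{(wg)(x)}\,e(-\psi(h)j(x)/p)\Big| \]
is substantial. The set $5\Omega-5\Omega$ is a translate $h_0+10\Omega$ of a box. By Lemmas \ref{gowers-lem} and \ref{freiman-box}, there are an extension $\Lambda'$ of low dimension and a homomorphism $\ell$ such that $\psi(h_0+h)=\ell(h')+c$ for a dense set of $h\in10\Omega$.

Let $\beta(h',x)=\ell(h')j(x)/p$, a bilinear form on $\Lambda'$. Lift $h$ and $x$ to $\Lambda'$, and localise both to its window $\W_1$ of radius $\rho_0$. The loss is moderate, since $\W_1$ projects into $\Omega-\Omega$. Thus $\Cor_2((wg)(y+\cdot),\beta;\W_1)$ is substantial for some $y$.

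Apply Lemma \ref{symmetry} with $k=2$. Its lower bound does not depend on the radius $\rho'$ of $\W'$. So we may take $\rho'$ substantial, but so small that $w$ varies negligibly on translates of $B(2\rho')$, and then discard $w$. We conclude that $\Cor_2(g(y'+\cdot)e(-P'),0;\W')$ is substantial for some $y'$ and some quadratic $P'$. Now apply \eqref{fourier} with $w_{\rho'}$, and lift $\theta$ to a real linear form.
\end{proof}

\emph{Remark.} The window in Proposition \ref{one} may be refined at will. Let $\Lambda_2$ be any extension of $\Lambda$ and let $\rho_2$ be small. Any function $\Xi$ supported on $B(3\rho)$ satisfies
\[ \sum_x\Xi(x)=\sum_{x_0\in B(4\rho)}\frac{\sum_{x\in\Lambda_2}w_{\rho_2}(x)\Xi(x_0+x)}{\sum_{x\in\Lambda_2}w_{\rho_2}(x)}, \]
and $w_\rho$ varies by at most $3\rho_2/\rho$ from $w_\rho(x_0)$ in each inner sum. So, once $\rho_2$ is below a substantial threshold, the proposition holds with $\Lambda_2$ and $\rho_2$ for suitable $n$ and $P$. The lower bound obtained for \eqref{one-eq} does not depend on $\rho_2$.

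\section{Step 4: From one translate to many}

\begin{proof}[Proof of Theorem \ref{local}]
Apply Proposition \ref{step1} to $E_0$. Pass to a dense subset of $E'$ on which the major forms have a common denominator $q$, and let $\gamma$ be the frequencies of the chart. Define the dual function
\[ u(n)=\E_{a,b}1_{E'}(a,b)c(a,b)f(n+a)f(n+b)\overline{f(n+a+b)}\,e(\phi(a,b)n/N). \]
By \eqref{start}, we can choose the unimodular constants $c(a,b)$ so that $\E_n\overline{f(n)}u(n)$ is substantial. Then $\|u\|_2$ is substantial. Fourier coefficients are bounded by the $U^2$-norm, so the Gowers--Cauchy--Schwarz inequality gives
\[ \|u\|_2^2\leq\Big(\E_{a,b}\big\|\overline u\,f(\cdot+a)f(\cdot+b)\overline{f(\cdot+a+b)}\big\|_{U^2}^4\Big)^{1/4}\leq\|u\|_{U^4}. \]

We may therefore apply Proposition \ref{one} to the $1$-bounded function $u$, with a substantial quantity in place of $\delta$. This does not change the meaning of our conventions on size. By the remark after that proposition, we may assume that its chart $\Lambda$ includes the frequencies $\gamma$ and $\gamma/q$. We may also assume that $\rho\leq1/400$, and that $\rho$ is so small that $\phi(a,b)-B_a(\tilde b)$ is negligible on $B(3\rho)$ for $(a,b)\in E'$.

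Write $\W=B(\rho)$ and $w=w_\rho$, and expand $u$ in \eqref{one-eq}. For a dense set of $a$, the quantity
\[ \frac1{|\W|}\E_{b\in G}\Big|\sum_{z\in\Lambda}w(z)f(n+a+\pi z)e(-P(z))\,F_a(\tilde b+z)\,e(B_a(\tilde b)(z))\Big| \]
is substantial, where $F_a$ is $1$-bounded. Write $\tilde b=y_0+y$ with $y_0\in B(1)$ and $y\in\W$, and fix a suitable $y_0$ for each $a$. Let $\beta_a$ be the linear part of $B_a$. Absorb $B_a(y_0)$ into $P$ to get a cubic polynomial $P_a$, and put $g_a=f_{n+a}e(-P_a)$. The substitution $x_1=-y$, $x_2=y+z$ shows that
\[ \Cor_2(wg_a,\beta_a;B(4\rho)) \]
is substantial.

Apply Lemma \ref{symmetry} for each $a$, and keep a dense set $A$ of $a$ for which it gives the same integer. We can then use a single window $\W'=B(\rho')$ for all $a\in A$. As before, we take $\rho'$ substantial but small enough for $w$ to be discarded. For $a\in A$ there is thus a quadratic $P_a'$ such that
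\begin{equation}\label{last}
\E_{y_1,y_2\in B(8\rho)}\Cor_2\big(g_a(y_1+y_2+\cdot)e(-P_a'),0;\W'\big)
\end{equation}
is substantial.

For $m\in G$ let $\kappa(m)$ be the supremum of $|\E_{x\in\W'}f(m+\pi x)e(-R(x))|$ over real cubic polynomials $R$. Apply \eqref{fourier} with the weight $|\W'|^{-1}\sum_{y_3\in B(3\rho')}1_{y_3+\W'}$. It shows that \eqref{last} is at most a moderate multiple of
\[ \E_{y_1,y_2,y_3}\,\kappa(n+a+\pi y_1+\pi y_2+\pi y_3). \]
The distribution of $(y_1,y_2,y_3)$ does not depend on $a$. Summing over $a\in A$, we find that $\E_{m\in G}\kappa(m)$ is substantial. This is the theorem, with $B=\pi\W'$.
\end{proof}

\section{Constructing the nilsequence}\label{nil-sec}

A cubic polynomial in $D$ variables has about $D^3$ coefficients, but only $O(D^2)$ of them need to appear in the nilmanifold.

Let $\mathcal P_j$ be the space of real polynomials on $\R^D$ of degree at most $j$. Let $\mathcal G$ be the group of transformations
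\[ (v,R):(x,s)\mapsto(x+v,\,s+R(x)),\qquad v\in\R^D,\ R\in\mathcal P_2, \]
of $\R^D\times\R$. It has the degree $3$ filtration $\mathcal G_{(2)}=\{0\}\times\mathcal P_1$, $\mathcal G_{(3)}=\{0\}\times\mathcal P_0$. Let $\Gamma$ consist of the elements for which $v$ and the coefficients of $R$ are integral. The unit translations, followed by the monomials in order of decreasing degree, form a Mal'cev basis. The bracket of a translation with a monomial is a partial derivative up to sign, so the structure constants lie in $\{0,\pm1,\pm2\}$. The dimension is $D+\binom{D+2}2$.

\begin{proof}[Proof of Theorem \ref{global}]
Extend $f$ by zero to $\Z/N'\Z$, with $N'$ a prime between $16N$ and $32N$. Its $U^4$-norm there is $\gg\delta$. Apply Proposition \ref{one}. Let $n_0$ be the base point and $D$ the dimension, and let $\alpha\in\R^D$ be the lift of $1$. Since $|B(\rho)|\geq(\rho/2)^DN'$, the function $f$ has correlation at least $\exp(-O_\eps(\log^{2+O(\eps)}(1/\delta)))$ on $[N]$ with
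\[ \chi(n)=\sum_{m\in\Z^D}w_\rho(m+t\alpha)e(P(m+t\alpha)),\qquad t=n-n_0. \]

Let $P^\flat$ be obtained from $P$ by reducing its coefficients modulo $1$ into $[0,1)$. Then $P-P^\flat$ is integer-valued on $\Z^D$. By Taylor's formula,
\[ P(m+t\alpha)\equiv P^\flat(m+t\alpha)+tR_1(m)+t^2R_2(m)+t^3R_3\pmod 1 \]
with $R_j\in\mathcal P_{3-j}$. Define
\[ \Psi(x,s)=w_\rho(x)e(P^\flat(x)+s),\qquad F(h\Gamma)=\sum_{m\in\Z^D}\Psi(h(m,0)). \]
The function $F$ is well defined, because $\Gamma$ preserves $\Z^D\times\Z$ and $\Psi$ has period $1$ in $s$. We have $\chi(n)=F(g(n)\Gamma)$, where
\[ g(n)=(\alpha,0)^t(0,R_1)^t(0,R_2)^{t^2}(0,R_3)^{t^3} \]
is a polynomial sequence adapted to the filtration.

At most one term in the sum defining $F$ is nonzero, so $|F|\leq1$. Left multiplication by an element with coordinates at most $\kappa\leq1/100$ changes $F$ by $O((\rho^{-1}+D^3)\kappa)$. So $F$ has moderate Lipschitz norm. Divide $F$ by this norm and rescale $\eps$.
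\end{proof}

\appendix

\section{Necessity of the exponent 2}\label{app}

\begin{proof}[Proof of Proposition \ref{lower}]
We compare the number of nearly orthogonal functions of large $U^4$-norm with the number of essentially different nilsequences.

Let $d=\lfloor c_0\log(1/\delta)\rfloor$ with $c_0$ a small constant. Let $p$ be a large prime and $N=(2p)^d$. The map $x\mapsto1+\sum x_i(2p)^{i-1}$ is a Freiman isomorphism from $\{0,\dots,p-1\}^d$ onto a set $X\subseteq[N]$ of density $2^{-d}$. For each homogeneous cubic $P$ over $\mathbb{F}_p$ in $d$ variables, let $f_P$ equal $e(P(x)/p)$ at the image of $x$, and let it vanish off $X$. Then
\[ \|f_P\|_{U^4}=\|1_X\|_{U^4}\gg2^{-d}, \]
so $\|f_P\|_{U^4}\geq\delta$. For $P\neq P'$, three Weyl differencing steps give $|\E f_P\overline{f_{P'}}|\leq(2/p)^{1/8}$.

Normalise the nilsequences in the hypothesis to be $1$-bounded, and let $2c\gg_\delta1$ be the assumed correlation. If a $1$-bounded function has correlation at least $c$ with $r$ of the $f_P$, then Cauchy--Schwarz gives $r^2c^2\leq r+r^2(2/p)^{1/8}$. So $r\leq2/c^2$ when $p$ is large. Consequently any $c$-net in $\ell^\infty[N]$ for these nilsequences has size
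\[ \gg_\delta p^{\binom{d+2}3}\gg_\delta N^{d^2/6}. \]

We now construct a net of size $O_\delta(N^{40m})$. There are $O_\delta(1)$ nilmanifolds to consider. On each of them, the admissible functions $F$ have a net of size $O_\delta(1)$. Multiply $g$ on the right by $\gamma_j^{\binom nj}$, with suitable $\gamma_j\in\Gamma$ in the $j$th group of the filtration, for $j=0,1,2,3$ in turn. This does not change the orbit, and it makes $g(0),\dots,g(3)$ bounded. Then
\[ g(n)=\exp(X_0+nX_1+n^2X_2+n^3X_3) \]
with $X_j=O_\delta(1)$. By the Baker--Campbell--Hausdorff formula, changing the $X_j$ by $N^{-10}$ moves $g(n)$ by $O_\delta(1/N)$ in the right-invariant metric, uniformly for $n\in[N]$. The $X_j$ have at most $4m$ coordinates in all, which gives the net.

Letting $p\to\infty$ we obtain $m\geq d^2/240$.
\end{proof}

Since \S\ref{nil-sec} converts a chart of dimension $D$ into a nilmanifold of dimension $O(D^2)$, it also follows that the dimension in Proposition \ref{one} cannot be taken to be $o(\log(1/\delta))$.

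\end{document}
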